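\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Proof}{\par\noindent\textsc{Proof}\quad}
\newcommand{\QED}{\ \rule{6pt}{6pt}\par\medskip}
\newcommand{\V}{\mathbf{V}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\rest}{{\restriction}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tm}{\operatorname{time}}

\begin{document}

\title{Locally countable orders may fail to embed\\ into the Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sacks conjectured that every locally countable partial order of size
continuum embeds into the Turing degrees. We prove that this statement is
independent of ZFC: when Sacks reals are added side by side, it fails for an
order of height three. In the other direction, we derive it from $\dd=\cc$.
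\end{abstract}

This paper applies a method from the study of measure and category to an old
question about the Turing degrees.

A partial order $P$ is \emph{locally countable} if each of its elements has
countably many predecessors. It \emph{embeds into the Turing degrees} if there
are reals $x_p\in2^\omega$, $p\in P$, such that $p\le q$ iff $x_p\le_T x_q$.
Such an order must be locally countable and have size at most
$\cc=2^{\aleph_0}$. In 1963 Sacks [S2] conjectured that these two conditions
are also sufficient. In [S1] he had obtained the following.

\begin{theorem}\label{sacks}
Every locally countable order of size at most $\aleph_1$ embeds into the Turing
degrees. In particular the conjecture follows from CH.\QED
\end{theorem}

Groszek and Slaman [GS1] showed that consistently some locally finite upper
semilattice of size $\aleph_2\le\cc$ has no embedding \emph{which preserves
joins}. For partial orders, the closest result known to us is due to Higuchi and
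Lutz [HL].

\begin{theorem}\label{hl}
Every locally countable order of size $\cc$ and height two embeds into the
Turing degrees. There is a locally countable Borel order of height three which
has no Borel embedding.\QED
\end{theorem}

We prove that an order of height three may have no embedding whatsoever.

The method is taken from [BGJS], where, following Burke, it is used to make all
meager filters null. Given a large set of reals in a product extension, one finds
isomorphic names for its members whose supports are disjoint outside a common
part. A theorem about closed sets then yields a condition which forces a
combination of these members into a forbidden place. In [BGJS] the combination
is the sum and the theorem is that of Steinhaus. Ros{\l}anowski and Shelah [RS]
gave an argument of this kind for a countable support product. Here the
combination is the Turing join, and Lemma~\ref{coding} replaces the theorem of
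Steinhaus. The idea in that lemma of letting several reals take turns in giving
each other bounds comes from the basis theorems of Groszek and Slaman [GS2] and
Lutz and Siskind [LS], on which the negative part of Theorem~\ref{hl} rests.
Those theorems produce a single tuple which codes a given real. For forcing we
need a whole product of perfect sets of such tuples.

\section{A model where Sacks' conjecture fails}

Together with Theorem~\ref{sacks}, the next result gives the independence.

\begin{theorem}\label{main}
Let $\V\models\mathrm{CH}$, let $\kappa=\kappa^{\aleph_0}\ge\aleph_2$, and let
$G$ be generic for the countable support product of $\kappa$ Sacks forcings.
In $\V[G]$ we have $\cc=\kappa$, and there is a locally countable order of size
$\cc$ and height three which does not embed into the Turing degrees.
\end{theorem}

By Theorems \ref{sacks} and \ref{hl}, neither $\aleph_2$ nor the height can be
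lowered.

\Proof Most of the work goes into the following property of the model.

\begin{theorem}\label{six}
In $\V[G]$, suppose that $X,Y\subseteq2^\omega$, that $|X|\ge\aleph_2$, and that
for every countable $A\subseteq X$ some member of $Y$ computes each member of
$A$. Then every real of $\V$ is computable from the join of six members of $Y$.
\end{theorem}

\Proof We begin with notation. Let $\Phi^w_e$ be the partial function computed
by the program $e$ with oracle $w$. Let $\tm(e,w)\in\omega\cup\{\infty\}$ be its
running time on input $0$. For finite $T$ the set $\{w:\tm(e,w)=T\}$ is clopen.

A \emph{box} on a countable set $D$ is a product $Q=\prod_{\xi\in D}Q_\xi$ of
nonempty perfect subsets of $2^\omega$. We write $D=\dom(Q)$. A \emph{subbox} of
$Q$ is a box on $D$ contained in $Q$. The conditions of our forcing are the boxes
on countable subsets of $\kappa$, and $Q'\le Q$ if $\dom(Q')\supseteq\dom(Q)$ and
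$Q'_\xi\subseteq Q_\xi$ for $\xi\in\dom(Q)$. Let $\dot s$ name the generic point
of $(2^\omega)^\kappa$. We use three standard facts about this forcing (see
[Ba]).
\begin{itemize}
\item Cardinals are preserved, and $\cc=\kappa$ in $\V[G]$.
\item If $\dot x$ names an element of $\omega^\omega$, then for densely many $Q$
there is a continuous $f:Q\to\omega^\omega$ such that
$Q\Vdash\dot x=f(\dot s\rest\dom(Q))$. We say that $f$ \emph{reads} $\dot x$.
\item (Sacks property) For every $h\in\omega^\omega\cap\V[G]$ there is
$\langle\Sigma_j:j\in\omega\rangle\in\V$ with $|\Sigma_j|\le2^j$ and
$h(j)\in\Sigma_j$ for all $j$. In particular $h$ is bounded by a function
from $\V$.
\end{itemize}

For a finite $F\subseteq D$ and $n\in\omega$, write $Q'\subseteq_{F,n}Q$ if $Q'$
is a subbox of $Q$ and
$$\{x\rest n:x\in Q'_\xi\}=\{x\rest n:x\in Q_\xi\}\quad\text{for }\xi\in F.$$
Suppose that $Q^{j+1}\subseteq_{F_j,n_j}Q^j$ for all $j$, where the finite sets
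$F_j$ increase to $D$ and the numbers $n_j$ increase. Suppose also that $n_j$ is
so large that, for $\xi\in F_j$, each node of length $j$ in the tree of $Q^j_\xi$
has at least two extensions of length $n_j$ in that tree. These extensions
survive in the intersection, so $\bigcap_jQ^j$ is a box. We call this
\emph{fusion}.

The next two lemmas are theorems of ZFC. The first one is well known.

\begin{lemma}\label{shrink}
Let $Q$ be a box, $F\subseteq\dom(Q)$ finite, and $n\in\omega$.
\begin{enumerate}
\item[(a)] Every dense open subset of $Q$ contains a box $Q'\subseteq_{F,n}Q$
which is clopen in $Q$.
\item[(b)] Every Borel function $\tau:Q\to\omega$ is bounded on some box
$Q'\subseteq_{F,n}Q$.
\end{enumerate}
\end{lemma}

\Proof For $\xi\in F$ cut $Q_\xi$ into pieces according to the first $n$ digits.
A choice of one piece for each $\xi\in F$ determines a subbox, which we call a
cell. Given a subbox $C$ of a cell, we may replace the chosen pieces, and the
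factors outside $F$, by the corresponding factors of $C$. The result is
$\subseteq_{F,n}Q$, it has $C$ as a cell, and it is clopen if $C$ is. Doing this
for each of the finitely many cells in turn proves (a).

In the same way, (b) follows once we know that every box $K\subseteq Q$ has a
subbox on which $\tau$ is constant. Some fiber of $\tau$ is comeager in a clopen
subbox $K'$ of $K$, so it contains the intersection of a sequence of dense open
subsets of $K'$. Apply (a) to these sets one after another and use fusion.\QED

\begin{lemma}\label{coding}
Let $Q$ be a box on a disjoint union $D=R\cup D_0\cup D_1\cup D_2$. Suppose that
for each $i<3$ we are given
\begin{itemize}
\item a continuous $w_i:Q\to2^\omega$ depending only on the coordinates in
$R\cup D_i$,
\item pairwise disjoint sets $B_{i,k},B'_{i,k}\subseteq D_i$ $(k\in\omega)$, with
bijections $\xi\mapsto\xi'$ from $B_{i,k}$ onto $B'_{i,k}$ such that
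$Q_\xi=Q_{\xi'}$,
\item continuous functions $e_{i,k}:Q\to\omega$ $(k\in\omega)$.
\end{itemize}
Assume that the open sets $O_{i,k}=\{z\in Q:\tm(e_{i,k}(z),w_i(z))<\infty\}$
satisfy:
\begin{enumerate}
\item[(1)] membership in $O_{i,k}$ depends only on the coordinates in
$R\cup B_{i,k}\cup B'_{i,k}$,
\item[(2)] $O_{i,k}$ meets every subbox of $Q$,
\item[(3)] if $z(\xi)=z(\xi')$ for all $\xi\in B_{i,k}$, then $z\notin O_{i,k}$.
\end{enumerate}
Then for every real $r$ there is a subbox $Q^*$ of $Q$ such that
$$r\le_T w_0(z)\oplus w_1(z)\oplus w_2(z)\quad\text{for all }z\in Q^*.$$
\end{lemma}

\Proof By (2) we can make the program $e_{i,k}(z)$ halt, and by (3) we can first
delay it as long as we please. The real $r$ will be coded by the order in which
the three oracles produce such late halting computations.

Fix a sequence $\langle i_j:j\in\omega\rangle\in3^\omega$ which computes $r$,
takes each value infinitely often, and satisfies $i_{j+1}\ne i_j$. Let
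$k_j=|\{m<j:i_m=i_j\}|$. Each pair $(i,k)$ equals $(i_j,k_j)$ for exactly one
$j$, and we write $B_j,B'_j,e_j,O_j$ for the objects indexed by this pair. Put
$$\Delta_{i,j}=\{z\in Q: z(\xi)=z(\xi')\text{ whenever }\xi\in B_m,\ m\ge j,\
i_m=i\}.$$
Thus $\Delta_{i,j}=\Delta_{i,j+1}$ if $i\ne i_j$. Choose finite sets $F_j$
increasing to $D$ such that $F_j$ is disjoint from $B_m\cup B'_m$ for all
$m\ge j$.

We construct boxes $Q=Q^0\supseteq Q^1\supseteq\cdots$ and integers
$$0=U_{-1}\le L_0<U_0\le L_1<U_1\le\cdots$$
such that $Q^j_\xi=Q^j_{\xi'}$ whenever $\xi\in B_m$ and $m\ge j$, and such that
for every $z\in Q^{j+1}$:
\begin{enumerate}
\item[$(\mathrm A_j)$] $e_{j+2}(z)\le L_j<\tm(e_j(z),w_{i_j}(z))\le U_j$;
\item[$(\mathrm B_j)$] if $i\ne i_j$ and $z\in\Delta_{i,j+1}$, then no
$e\le U_{j-1}$ satisfies $L_j<\tm(e,w_i(z))<\infty$;
\item[$(\mathrm C_j)$] if $j\ge1$, then no $e\le U_{j-2}$ satisfies
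$L_{j-1}<\tm(e,w_{i_j}(z))\le L_j$;
\item[$(\mathrm D_j)$] if $j\ge1$ and $i\notin\{i_{j-1},i_j\}$, then no
$e\le U_{j-2}$ satisfies $L_{j-1}<\tm(e,w_i(z))\le U_j$.
\end{enumerate}

Suppose that $Q^j$ is given, and choose $n_j$ as fusion requires. We shrink $Q^j$
finitely many times, always in the sense of $\subseteq_{F_j,n_j}$, and denote the
current box by $K$. The following observation is used twice.

\begin{quote}
$(*)$ Fix $i$, and let $E$ be the union of the sets $B_m\cup B'_m$ with $m\ge j$
and $i_m=i$. Suppose that $K_\xi=K_{\xi'}$ for all pairs $\xi,\xi'$ in $E$, and
that $N$ is an open set containing $K\cap\Delta_{i,j}$. Then we can get
$K\subseteq N$ by shrinking only factors in $E$, keeping these equalities.
\end{quote}
Indeed, choose $c_\xi\in K_\xi$ for $\xi\in E$ with $c_\xi=c_{\xi'}$. The compact
set $\{z\in K:z\rest E=c\}$ is contained in $N$. So it suffices to intersect
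finitely many factors $K_\xi$, $\xi\in E$, with small clopen neighborhoods of
$c_\xi$, treating $\xi$ and $\xi'$ alike. This is allowed because
$E\cap F_j=\emptyset$.

\medskip
\textsc{Step 1} Do the following for each of the two $i\ne i_j$. Consider the
projection of $K$ to
$$(R\cup D_i)\setminus\bigcup\{B'_m:m>j,\ i_m=i\}.$$
Complete each point $z$ of this projection by putting $z(\xi')=z(\xi)$ at the
omitted coordinates of $D_i$. This determines $w_i(z)$. Let $\tau(z)$ be the
largest finite value of $\tm(e,w_i(z))$ for $e\le U_{j-1}$, or $0$ if there is
none. The function $\tau$ is Borel. Use Lemma~\ref{shrink}(b) to make it bounded,
and then copy the new factor at $\xi$ to each omitted coordinate $\xi'$.

Let $L_j\ge U_{j-1}$ exceed both bounds and the maximum of $e_{j+2}$ on the
compact set $Q$. This gives $(\mathrm B_j)$ and the first inequality of
$(\mathrm A_j)$. We still have $K_\xi=K_{\xi'}$ for all $\xi\in B_m$, $m\ge j$.

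\medskip
\textsc{Step 2} Let $N$ be the clopen set of those $z$ which satisfy
$(\mathrm C_j)$ and $\tm(e_j(z),w_{i_j}(z))>L_j$. It contains
$K\cap\Delta_{i_j,j}$, by (3) and, if $j\ge1$, by $(\mathrm B_{j-1})$. Apply
$(*)$ with $i=i_j$.

\medskip
\textsc{Step 3} Now we give up the equality of the factors on $B_j$ and $B'_j$.
By (1) and (2), $O_j$ determines a dense open subset of the projection of $K$ to
$R\cup B_j\cup B'_j$. By Lemma~\ref{shrink}(a) we can shrink these factors so that
$K\subseteq O_j$. By compactness $\tm(e_j(z),w_{i_j}(z))$ has a bound $U_j$ on
$K$. This completes $(\mathrm A_j)$.

\medskip
\textsc{Step 4} If $j\ge1$, let $i\notin\{i_{j-1},i_j\}$. By $(\mathrm B_{j-1})$,
the clopen set of points satisfying $(\mathrm D_j)$ contains $K\cap\Delta_{i,j}$.
Step 3 did not change the factors in $D_i$, so $(*)$ applies. The resulting box
is $Q^{j+1}$.

\medskip
Let $Q^*=\bigcap_jQ^j$ and fix $z\in Q^*$. From the three oracles $w_i(z)$ we
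compute the numbers $i_j$, together with numbers $T_j$ such that
$L_j<T_j\le U_j$. The values for $j=0,1$ are built into the algorithm. For
$j\ge2$, search for the least $T>T_{j-1}$ such that
$$\tm(e,w_i(z))=T\quad\text{for some }e\le T_{j-2}\text{ and some }i\ne i_{j-1}.$$
By $(\mathrm A_{j-2})$ we have $e_j(z)\le T_{j-2}$. By $(\mathrm A_j)$ this
program halts with oracle $w_{i_j}(z)$ at a time in $(L_j,U_j]$, and
$L_j\ge U_{j-1}\ge T_{j-1}$. Hence the search ends, with $T\le U_j$.

Let $e,i$ be any witnesses for $T$. Then $e\le U_{j-2}$ and $T>L_{j-1}$. So
$i=i_j$ by $(\mathrm D_j)$, and then $T>L_j$ by $(\mathrm C_j)$. We have found
$i_j$, and we put $T_j=T$. Since the sequence $\langle i_j:j\in\omega\rangle$
computes $r$, the lemma follows.\QED

We return to Theorem~\ref{six} and work in $\V$. Let $p$ force the hypothesis
about $\dot X$ and $\dot Y$, and let $r\in2^\omega$. It suffices to find an
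extension of $p$ which forces the conclusion for $r$.

Let $\dot x_\alpha$, $\alpha<\omega_2$, be names which $p$ forces to denote
distinct members of $\dot X$. Choose $p_\alpha\le p$ and continuous
$f_\alpha:p_\alpha\to2^\omega$ reading $\dot x_\alpha$. By CH the $\Delta$-system
lemma applies to the domains, and over a fixed countable root the pairs
$(p_\alpha,f_\alpha)$ have only $\aleph_1$ isomorphism types. So there is
$W\subseteq\omega_2$ of size $\aleph_2$ such that:
\begin{itemize}
\item for $\alpha\in W$ we have $\dom(p_\alpha)=R_0\cup C_\alpha$, where $R_0$
and the sets $C_\alpha$ are pairwise disjoint,
\item for $\alpha,\beta\in W$ the identity on $R_0$, together with an order
isomorphism $\pi_{\alpha\beta}:C_\alpha\to C_\beta$, carries
$(p_\alpha,f_\alpha)$ to $(p_\beta,f_\beta)$.
\end{itemize}
We also write $f_\alpha(z)$ for $f_\alpha(z\rest\dom(p_\alpha))$.

Choose distinct $\alpha(\nu,k)\in W$ for $\nu<\omega_2$ and $k\in\omega$. Since
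supports are countable, for each $\nu$ the conditions $p_{\alpha(\nu,k)}$,
$k\in\omega$, have a common extension $q_\nu$. Let $\dot y_\nu$ name a member of
$\dot Y$ which computes each $\dot x_{\alpha(\nu,k)}$. Extending $q_\nu$, we may
assume that there are continuous functions on $q_\nu$ reading $\dot y_\nu$, a
sequence of programs for these reductions, and the running times of these
programs on all inputs. Call the first two functions $g_\nu$ and $h_\nu$. Then
\begin{equation}\tag{$\dagger$}
\Phi^{g_\nu(z)}_{h_\nu(z)(k)}=f_{\alpha(\nu,k)}(z)
\quad\text{for all }z\in q_\nu\text{ and }k\in\omega.
\end{equation}
To see this, fix $k$ and an input. The points $z$ at which the program fails to
give the right output within the time read from $z$ form a clopen set. If this
set were nonempty it would contain a subbox, which would force the reduction to
fail.

We now repeat the counting argument for the conditions $q_\nu$. For $\aleph_2$
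many $\nu$ the sets $\dom(q_\nu)$ form a $\Delta$-system with a root
$R\supseteq R_0$. Discard the countably many $\nu$ for which some
$C_{\alpha(\nu,k)}$ meets $R$. By CH we may also assume that any two remaining
conditions $q_\nu,q_\mu$ agree on $R$, and that for every $k$ the map
$\pi_{\alpha(\nu,k)\alpha(\mu,k)}$ carries the factors of $q_\nu$ on
$C_{\alpha(\nu,k)}$ to those of $q_\mu$ on $C_{\alpha(\mu,k)}$.

Take six distinct remaining indices $\nu_i,\mu_i$ $(i<3)$, and let $Q$ be the box
obtained by putting the six conditions together. Define
$$D_i=(\dom(q_{\nu_i})\cup\dom(q_{\mu_i}))\setminus R,\qquad
w_i(z)=g_{\nu_i}(z)\oplus g_{\mu_i}(z).$$
Given $i$ and $k$, write $\alpha=\alpha(\nu_i,k)$ and $\beta=\alpha(\mu_i,k)$.
Let $B_{i,k}=C_\alpha$, $B'_{i,k}=C_\beta$ and $\xi'=\pi_{\alpha\beta}(\xi)$.
Let $e_{i,k}(z)$ be the following program. It runs $h_{\nu_i}(z)(k)$ on the left
half of its oracle and $h_{\mu_i}(z)(k)$ on the right half, on the inputs
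$0,1,2,\dots$, and halts when the two outputs differ. By $(\dagger)$,
$$O_{i,k}=\{z\in Q:f_\alpha(z)\ne f_\beta(z)\}.$$
This gives (1). Condition (3) holds because $f_\alpha$ and $f_\beta$ are
isomorphic over $R_0$. Condition (2) holds because a subbox disjoint from
$O_{i,k}$ would force $\dot x_\alpha=\dot x_\beta$.

Let $Q^*$ be given by Lemma~\ref{coding}. The conclusion of the lemma is a
$\Pi^1_1$ statement about codes from $\V$, so it remains true in the extension.
Therefore $Q^*\le p$ forces that $r$ is computable from the join of the six reals
$\dot y_{\nu_i},\dot y_{\mu_i}$. This proves Theorem~\ref{six}.\QED

The next lemma passes from reals of $\V$ to arbitrary reals.

\begin{lemma}\label{all}
In $\V[G]$, let $x_n$ $(n\in\omega)$ and $y_S$ $(S\subseteq\omega)$ be reals such
that $x_n\le_Ty_S$ iff $n\in S$. Then for every real $x$ there are
$S\subseteq\omega$ and a real $r\in\V$ with $x\le_Ty_\omega\oplus y_S\oplus r$.
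\end{lemma}

\Proof Choose $d\in\omega^\omega$ with $x_n=\Phi^{y_\omega}_{d(n)}$. Divide
$\omega$ into consecutive intervals $J_j$ of length $j+2$. By the Sacks property
there is a family $\sigma=\langle\sigma_u:u\in2^{<\omega}\rangle\in\V$ of finite
functions such that for every $j$ we have $d\rest J_j=\sigma_{u_j}$ for some
$u_j\in2^j$. Define $S$ by letting its characteristic function on $J_j$ consist of
the digit $x(j)$ followed by the string $u_{j+1}$. Put
$$I=\{e:\Phi_e^{y_\omega}\text{ is total and computable from }y_S\}.$$
Then $n\in S$ iff $d(n)\in I$. Knowing $u_j$, we obtain $d\rest J_j$ from
$\sigma$, then $S\cap J_j$ from $I$, and hence $x(j)$ and $u_{j+1}$. Since $u_0$
is the empty string, $x\le_TI\oplus\sigma$.

The set $I$ is $\Sigma^0_3$ in $y_\omega\oplus y_S$, so it is computable from the
third jump of this real. For every real $v$ there is $g\in\omega^\omega\cap\V$
such that $\tm(e,v)\le g(e)$ whenever $\tm(e,v)$ is finite, and then
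$v'\le_Tv\oplus g$. Apply this three times, and let $r$ code $\sigma$ and the
three functions.\QED

We can now finish the proof of Theorem~\ref{main}, using essentially the order of
[HL]. Work in $\V[G]$. Let $P$ be the disjoint union of three levels. The bottom
level is $Z=\omega_2\cup\{*\}$, where $*$ is a new point. The middle level
consists of all countable sets $A\subseteq Z$. The top level consists of all
finite families $\mathcal A$ of such sets. Put $\alpha<A$ if $\alpha\in A$,
$A<\mathcal A$ if $A\in\mathcal A$, and $\alpha<\mathcal A$ if
$\alpha\in\bigcup\mathcal A$. This order is locally countable, and has height
three and size $\aleph_2^{\aleph_0}=\cc$.

Suppose that $P$ embeds, and call the images $x_\alpha$, $y_A$ and
$v_{\mathcal A}$. By Lemma~\ref{all} there are $S\subseteq\omega$ and $r\in\V$
with $x_*\le_Ty_\omega\oplus y_S\oplus r$. Apply Theorem~\ref{six} to
$\{x_\alpha:\alpha<\omega_2\}$ and
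$\{y_A:A\subseteq\omega_2\text{ countable}\}$. We get
$A_1,\dots,A_6\subseteq\omega_2$ with $r\le_Ty_{A_1}\oplus\dots\oplus y_{A_6}$.
For $\mathcal A=\{\omega,S,A_1,\dots,A_6\}$ it follows that
$x_*\le_Tv_{\mathcal A}$. But $*\notin\bigcup\mathcal A$, a contradiction.\QED

\section{Embeddings which exist without CH}

Let $\dd$ be the least size of a dominating family in $\omega^\omega$. The model
of Theorem~\ref{main} satisfies $\dd<\cc$, and we show that this is unavoidable.
It is folklore that CH can be replaced by Martin's axiom in Theorem~\ref{sacks}.
A much weaker assumption suffices.

\begin{theorem}\label{dom}
If $\dd=\cc$, then every locally countable order of size at most $\cc$ embeds
into the Turing degrees.
\end{theorem}

\Proof Let $P$ be such an order. An \emph{edge} is a pair $(p,q)$ with $q<p$. A
\emph{schedule} assigns a positive integer $t(p,q)$ to each edge, in such a way
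that edges with the same first point get different numbers. For $E\subseteq P$
let $\cl_n(E)$ be the least set which includes $E$, and contains $q$ whenever it
contains $p$ and $t(p,q)\le n$. Given labels $\rho(p)\subseteq\omega$, say that
$E$ is \emph{separated at $n$} if $p\mapsto\rho(p)\cap n$ is one-to-one on
$\cl_n(E)$.

The following lemma holds in ZFC. It adapts the usual construction by finite
extensions with coding into columns.

\begin{lemma}\label{schedule}
Suppose that $P$ has a schedule and labels such that every finite subset of $P$
is separated at infinitely many $n$. Then $P$ embeds into the Turing degrees.
\end{lemma}

\Proof Let $\langle k,m\rangle=2^k(2m+1)$, so that $m<\langle k,m\rangle$. We
define $0=\ell_0<\ell_1<\cdots$, and at stage $n$ we define all the reals $x_p$ on
$[\ell_n,\ell_{n+1})$, subject to the rule
\begin{equation}\tag{$\ddagger$}
x_p(\langle k,m\rangle)=x_q(m)\quad\text{if }t(p,q)=k\text{ and }
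\langle k,m\rangle\ge\ell_k.
\end{equation}
This ensures that $q<p$ implies $x_q\le_Tx_p$. At stage $n$ the rule involves only
edges with $t(p,q)\le n$.

At stage $n$ call $p$ \emph{regular} if $\{p\}$ is separated at $n$. For such $p$
consider the structure on $\cl_n(\{p\})$ consisting of the distinguished point
$p$, the edges with $t\le n$ marked by their numbers, and the string
$x_q\rest\ell_n$ attached to each point $q$. Renaming each $q$ as $\rho(q)\cap n$
gives the \emph{type} of $p$. The set $\mathcal T$ of types which occur is finite.
If $p$ has type $s$ and $t(p,q)=k\le n$, then $q$ is regular and its type depends
only on $s$ and $k$. Denote it by $sk$.

Let $C\subseteq\mathcal T$ be closed under the partial maps $s\mapsto sk$. A family
$\langle\sigma_s:s\in C\rangle$ of binary strings of equal length is
\emph{admissible} if each $\sigma_s$ extends the string at the distinguished point
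of $s$, and
$$\sigma_s(\langle k,m\rangle)=\sigma_{sk}(m)\quad\text{whenever $sk$ is defined and }
\ell_n\le\langle k,m\rangle<|\sigma_s|.$$
If an admissible family on $\mathcal T$ is lengthened admissibly on $C$, then the
other strings can be lengthened to match: fill in their digits in increasing
order of position. Their new digits at positions $\langle0,m\rangle$ may be chosen
freely.

Start with the admissible family on $\mathcal T$ of length $\ell_n$. Let $C(s)$ be
the least closed set containing $s$. Treat in turn the finitely many triples
$(s,s',e)$ with $s,s'\in\mathcal T$, $s'\notin C(s)$ and $e\le n$. Pick a position
$a=\langle0,m\rangle$ beyond the current length. Suppose that on $C(s)$ there is an
admissible extension of the current family, of length greater than $a$, for which
$\Phi_e^{\sigma_s}(a)$ converges. Then adopt it, and lengthen the other strings so
that $\sigma_{s'}(a)$ differs from the output. If there is none, do nothing.

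Finally lengthen the family to some length $\ell_{n+1}>\ell_n$. For regular $p$ of
type $s$ put $x_p\rest\ell_{n+1}=\sigma_s$. For all other $p$ simultaneously, fill
in the digits in increasing order of position, following $(\ddagger)$ where it
applies and writing $0$ elsewhere. This ends stage $n$.

Suppose that $q\not\le p$ and $e\in\omega$. Take $n\ge e$ at which $\{p,q\}$ is
separated. At stage $n$ the points of $\cl_n(\{p,q\})$ are regular and have
distinct types. Let $s,s'$ be the types of $p,q$. Then $C(s)$ is in bijection with
$\cl_n(\{p\})$, which does not contain $q$. So the triple $(s,s',e)$ was treated,
with some position $a$. If an extension was adopted, then
$\Phi_e^{x_p}(a)\ne x_q(a)$. If not, then $\Phi_e^{x_p}(a)$ diverges, because for
every large $\ell$ the strings $x_b\rest\ell$, $b\in\cl_n(\{p\})$, form an
admissible extension on $C(s)$. Hence $x_q\not\le_Tx_p$.\QED

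Write $P$ as the union of a continuous increasing chain
$\langle P_\alpha:\alpha<\cc\rangle$ of downward closed sets, with
$P_0=\emptyset$ and each $P_{\alpha+1}\setminus P_\alpha$ countable. We define the
schedule and the labels on $P_\alpha$ by recursion, keeping the following true.
\begin{quote}
$(**)$ For every finite set $E$ of labelled points and every $k$ there is $n>k$
such that $E$ is separated at $n$ and $|\rho(p)\cap n|>k$ for all $p\in\cl_n(E)$.
\end{quote}
Later steps do not change the closures of subsets of $P_\alpha$, so $(**)$
persists at limits. We will use that for any family of fewer than $\dd$ functions
there is a strictly increasing positive $g$ which exceeds each of them infinitely
often.

At a successor step, first add the new points one at a time, ignoring their
edges. Let $a$ be the next point. For each finite set $E$ of points already
labelled, let $h_E(k)$ witness $(**)$ for $E$ and $k$. There are fewer than
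$\cc=\dd$ such functions. Take $g$ as above, and let $\rho(a)$ be its range. If
$n=h_E(k)<g(k)$, then $|\rho(a)\cap n|\le k$, so $E\cup\{a\}$ is separated at $n$.
This happens for arbitrarily large $k$, and $\rho(a)$ is infinite. Thus $(**)$ is
preserved.

Next list the new edges without repetition as $(p_0,q_0),(p_1,q_1),\dots$; the
list may be finite. For finite $E\subseteq P_{\alpha+1}$ let
$E_j=E\cup\{q_i:i<j\}$. Let $h_E(j)$ witness $(**)$ for $E_j$ and $j$, with the new
edges still ignored. Take $g$ for these functions and put $t(p_j,q_j)=g(j)$. If
$n=h_E(j)<g(j)$, then the new $\cl_n(E)$ is contained in the old $\cl_n(E_j)$. So
$(**)$ is preserved again.

In the end $(**)$ holds for $P$, and Lemma~\ref{schedule} applies.\QED

The converse of Theorem~\ref{dom} is not provable.

\medskip
\textsc{Example} Add $\aleph_2$ random reals $\rho(\alpha)\subseteq\omega$ to a
model $\V$ of CH, using the measure algebra. Then $\dd=\aleph_1<\cc=\aleph_2$, and
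yet Sacks' conjecture holds.

Let $P$ be a locally countable order on $\omega_2$ in the extension. By the ccc
its edges belong to a directed graph in $\V$ in which countably many edges leave
each point. In $\V$ this graph has a schedule with $|\cl_n(\{p\})|=o(n)$ for every
$p$. To see this, proceed as above along a chain of sets closed under outgoing
edges. At a successor step choose the increasing numbers $g(j)=t(p_j,q_j)$ so that
the old $\cl_n(\{q_0,\dots,q_j\})$ has at most $n/(j+1)$ elements for all
$n\ge g(j)$.

For a finite $E$, the probability that $E$ is not separated at $n$ by the random
labels is at most $|\cl_n(E)|^2\,2^{-n}$. By the Borel--Cantelli lemma $E$ is
separated at all but finitely many $n$. Restricting the schedule to the edges of
$P$ only makes the closures smaller, so Lemma~\ref{schedule} applies.\QED

The proof of Theorem~\ref{six} uses the product structure of the forcing. We do
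not know whether Sacks' conjecture holds in the iterated Sacks model.

\end{document}
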